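\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Generic drums with holes]{A generic drum is determined by its spectrum, however many holes it has}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
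We consider the Dirichlet Laplacian on bounded, connected, smooth planar domains with any number of holes. We show that a generic such domain, in the sense of Baire category in the $C^\infty$ topology, is determined up to congruence by its eigenvalues among all bounded, connected, smooth planar domains. Neither domain is assumed to be convex, symmetric, or analytic, and the two are not assumed to be close.

When there are holes, the heat invariants cannot give such a result: they add up the contributions of the boundary curves, and they do not change when a hole is moved. We first separate the curves and recover the shape of each, by studying the effect on the spectrum of a fine corrugation of one curve. We then recover the positions of the holes from exponentially small terms in the variation of the heat trace.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}

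Let $\cD$ be the set of bounded, connected, open subsets of $\R^2$ with $C^\infty$ boundary. For $\Omega\in\cD$, let $E_1<E_2\le\dots$ be the Dirichlet eigenvalues of $-\Delta$, repeated according to multiplicity. Two domains are \emph{isospectral} if these sequences coincide.

Let $\nu$ be the inward unit normal. For small real $f\in C^\infty(\partial\Omega)$, let $\Omega[f]$ be the domain with boundary $\{x+f(x)\nu(x)\}$. The charts $f\mapsto\Omega[f]$ define the $C^\infty$ topology on $\cD$, in which $\cD$ is a second-countable Baire space. A subset is \emph{residual} if it contains a countable intersection of open dense sets.

\begin{theorem}[Generic spectral determination]\label{thm:main}
There exists a residual set $\mathcal R\subset\cD$ such that, if $\Omega\in\mathcal R$ and $\wt\Omega\in\cD$ are isospectral, then they are congruent.
\end{theorem}

In particular, every smooth domain, of any connectivity, has arbitrarily small smooth perturbations that are spectrally determined.

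Theorem \ref{thm:main} is the combination of the next two results. The \emph{holes} $H_1,\dots,H_{r-1}$ of $\Omega$ are the bounded components of its complement. Let $g=(g_1,\dots,g_{r-1})$ be isometries of $\R^2$ such that the sets $g_iH_i$ are disjoint and lie strictly inside the outer boundary of $\Omega$. The \emph{rearrangement} $\Omega^g$ is the domain with the same outer boundary and with these sets as its holes.

\begin{theorem}[The shapes of the boundary curves]\label{thm:curves}
For $\Omega$ in a residual subset of $\cD$, every $\wt\Omega\in\cD$ isospectral to $\Omega$ is congruent to a rearrangement of $\Omega$.
\end{theorem}

\begin{theorem}[The positions of the holes]\label{thm:holes}
For $\Omega$ in a residual subset of $\cD$, no rearrangement $\Omega^g$ with $g\ne(\mathrm{id},\dots,\mathrm{id})$ is isospectral to $\Omega$.
\end{theorem}

\subsection{Discussion of Theorem \ref{thm:main} in the context of Kac's question}

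Kac \cite{Ka66} asked whether a planar domain is determined by its Dirichlet spectrum. Gordon, Webb, and Wolpert \cite{GWW92} found non-congruent isospectral polygons. For smooth domains the question is open; see \cite{DH13} and the recent account \cite{CK26}.

The positive results in the literature concern special domains. Discs, certain nearly circular ovals (Watanabe \cite{Wa00}), and ellipses of small eccentricity (Hezari and Zelditch \cite{HZ22}) are determined among all smooth domains. Zelditch \cite{Ze09} proved that a generic simply connected analytic domain with a mirror symmetry is determined among domains of the same kind. For arbitrary smooth domains, including those with holes, isospectral sets are compact \cite{Me83,OPS89}.

More recently, Zhou \cite{Zh26} showed that analyticity of the boundary is a spectral invariant among strictly convex domains. For the Steklov spectrum, Hu, Shi, and Tang \cite{HST26} constructed non-congruent isospectral analytic convex domains. A finite-dimensional precedent for Theorem \ref{thm:main} is Wolpert's theorem \cite{Wo79} that a generic closed hyperbolic surface is spectrally determined.

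Theorem \ref{thm:main} does not answer Kac's question for every smooth domain. It is a statement about category and not about measure, and it does not certify any given domain. The competitor $\wt\Omega$ need not be generic, but it must be smooth and connected.

\subsection{The ideas behind the proofs of Theorems \ref{thm:curves} and \ref{thm:holes}}

The proof of Theorem \ref{thm:curves} has four ingredients.
\begin{enumerate}
\item If $\Omega$ is generic and $\wt\Omega$ is isospectral to it, then densely many domains near $\Omega$ have an isospectral partner near $\wt\Omega$. This is the argument behind Fort's theorem on semicontinuous set-valued maps \cite{Fo51}. We may therefore add to the curvature of one boundary curve a small oscillation $2\eps\Re(e^{i\om s}\phi(s))$, with an envelope $\phi$ of our choice.
\item The heat invariants control Sobolev norms of the curvature, as in Melrose's compactness theorem \cite{Me83}. They force the partner to carry an oscillation of the same frequency. Its envelope $\wt\phi$ may, a priori, be spread over all the boundary curves.
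\item The trace of a power of the resolvent near the Bragg frequency $\om/2$ determines the distribution of the curvature with respect to $|\wt\phi|^2ds$. To compute this trace we use Hadamard's variational formula and an operator-valued version of the factorisation of the Laplacian in \cite{LU89}. Given this distribution, the heat invariants show that $\wt\phi$ has no more kinetic energy than $\phi$.
\item Envelopes that minimise an energy leave no freedom for $\wt\phi$. One family of such envelopes matches the curves with each other. A second identifies an arc of a curve. A third extends the identification to the whole curve, in the spirit of the half-inverse theorem of \cite{HL78}. The curves are treated in order of decreasing length.
\end{enumerate}

Theorem \ref{thm:holes} is proved by transversality, as in \cite{Uh76,He05}. There are finitely many position parameters, so it is enough to show that isospectrality imposes infinitely many independent conditions. At a boundary point at distance $d$ from a hole, that hole contributes a term of size roughly $e^{-d^2/t}$ to the gradient of the heat trace (compare \cite{Va67}). Different values of $d$ give independent conditions.

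\subsection{Outline of the paper}
Section \ref{sec:prelim} collects results about genericity and about corrugated domains. Section \ref{sec:curves} proves Theorem \ref{thm:curves}, using trace asymptotics that are proved in Section \ref{sec:trace}. Section \ref{sec:holes} proves Theorem \ref{thm:holes}. Appendix \ref{app} states the classical results that we use.

\section{Results about genericity and corrugated domains}\label{sec:prelim}

We parametrise each boundary curve by arclength, $\gamma:\R/L\Z\to\R^2$, with the domain on the left. Thus $\nu=\gamma'^\perp$ and $\gamma''=\kappa\nu$. The integral of $\kappa$ is $2\pi$ on the outer curve and $-2\pi$ on the others. To first order in $f$, the curvature and length element of $\partial(\Omega[f])$ are
\begin{equation}\label{eq:linear}
\kappa+f''+\kappa^2f\qquad\text{and}\qquad(1-\kappa f)\,ds.
\end{equation}
We write $D=-i\partial_s$, and $a=\sum\widehat a(\xi)e^{i\xi s}$ with $\xi\in(2\pi/L)\Z$. Fourier multipliers act on each curve separately. The $L^2$ norm on the boundary is $\|\cdot\|$, and $\|a\|_{H^k_\om}:=\|\langle D/\om\rangle^ka\|$.

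\subsection{Genericity}

\begin{lemma}[Isospectral partners persist]\label{lem:baire}
Given a residual set $\cG\subset\cD$, there exists a residual set $\cG^*\subset\cG$ with the following property. Let $\Omega\in\cG^*$, let $\wt\Omega$ be isospectral to $\Omega$, and let $B$ be a neighbourhood of $\wt\Omega$. Then the domains in $\cG$ that are isospectral to some member of $B$ are dense in a neighbourhood of $\Omega$.
\end{lemma}

\begin{proof}
Let $(B_m)$ be a countable base, and let $A_m$ be the set of domains in $\cG$ isospectral to a member of $B_m$. The boundary of the closed set $\overline{A_m}$ is nowhere dense. Let $\cG^*$ be $\cG$ with all these boundaries removed. If $\wt\Omega\in B_m\subset B$, then $\Omega\in A_m$, and so $\Omega$ is an interior point of $\overline{A_m}$.
\end{proof}

\begin{lemma}[Eliminating finitely many parameters]\label{lem:sard}
Let $V$ be a manifold with $\dim V<m$. Let $F$ be a continuous map from an open subset of $C^\infty(\partial\Omega)\times V$ to $\R^m$, with continuous directional derivatives. The set of $f$ for which there exists $v$ with $F(f,v)=0$ and $d_fF(f,v)$ surjective is meagre.
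\end{lemma}

\begin{proof}
At such a point choose $f_1,\dots,f_m$ whose images under $d_fF$ form a basis. This remains true on a neighbourhood of $U\times K$, where $U$ is an open neighbourhood of $f$ and $K$ is a compact neighbourhood of $v$. The set $A$ of $f_0\in U$ for which $F(f_0,\cdot)$ vanishes somewhere on $K$ is closed in $U$.

For $f_0\in U$, the zeros of $(a,v)\mapsto F(f_0+\sum a_if_i,v)$ near $\{0\}\times K$ form a $C^1$ manifold of dimension $\dim V$. Its projection to $a\in\R^m$ has measure zero, so $A$ has empty interior. Countably many sets $U\times K$ cover the points in question.
\end{proof}

\begin{lemma}[Generic curvature]\label{lem:morse}
The set $\mathcal M$ of domains with the following two properties is residual.

(M1) The boundary curves have distinct lengths. The critical points of $\kappa$ on $\partial\Omega$ have distinct critical values, and $\kappa''\ne0$ and $\kappa'''\ne0$ at each of them.

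(M2) Let $x\ne x'$ be boundary points, and let $c\ge0$ with $c\kappa(x)\ne1$. No isometry takes the parallel curve $\gamma+c\nu$, at $x+c\nu(x)$, to a curve having contact of infinite order with $\partial\Omega$ at $x'$.
\end{lemma}

\begin{proof}
Each way in which (M1) can fail is a system of $m$ equations in $m-1$ unknown boundary points, with $m\le3$. The parallel curve has curvature $\pm\kappa/(1-c\kappa)$ and length element $|1-c\kappa|ds$. So if (M2) fails, then $(\kappa,\kappa',\kappa'',\kappa''')(x')$ is one of finitely many smooth functions of $c$ and of the same quantities at $x$. These are four equations in the three unknowns $x,x',c$. By \eqref{eq:linear}, finite jets of $\kappa$ at distinct points can be varied independently, and so can the lengths. Now apply Lemma \ref{lem:sard}.
\end{proof}

\subsection{Corrugated domains}

Fix an integer $N\ge100$, let $\om\to\infty$ along a sequence, and set $\eps:=\om^{-N}$. For a domain with curvature $\kappa$, define
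\[
\psi:=\eps^{-1}(D/\om)^{N+2}\,1_{(0,\infty)}(D)\kappa .
\]

\begin{definition}[Corrugated sequence]
A sequence $\Omega_\om\in\cD$ is \emph{corrugated} if
\begin{itemize}
\item[(C1)] it lies in a sufficiently small $C^{10}$ neighbourhood of a fixed domain, so that the boundaries have collars of uniform width;
\item[(C2)] $\|\kappa^{(k)}\|\le C_k\om^{(k-N)_+}$ for every $k$;
\item[(C3)] $\|\psi\|+\om^{-1}\|(D^2-\om^2)\psi\|\le C$.
\end{itemize}
\end{definition}

Since $\psi$ has positive frequencies, (C3) implies that $\|(D-\om)\psi\|\le C$. For $\theta\in\R$, let
\[
\mathcal K_\theta(\psi):=\Big\|\Big(\frac{D^2-\om^2}{2\om}-\theta\Big)\frac D\om\psi\Big\|^2.
\]

\begin{lemma}[Consequences of the heat invariants]\label{lem:heat}
Let $\Omega_\om$ be corrugated, and let $\wt\Omega_\om$ be isospectral to $\Omega_\om$ and satisfy (C1). Then $\wt\Omega_\om$ is corrugated. If, in addition, $\int\kappa^2|\psi|^2-\int\wt\kappa^2|\wt\psi|^2\to0$, then $\mathcal K_\theta(\psi)-\mathcal K_\theta(\wt\psi)\to0$ for every $\theta$.
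\end{lemma}

\begin{proof}
We use the spectral invariants
\[
I_k=\|\kappa^{(k)}\|^2+\beta_k\int\kappa^2(\kappa^{(k-1)})^2\,ds+Q_k
\]
of Theorem \ref{thm:melrose}. Suppose that (C2) holds up to order $k-1$. In each monomial of $Q_k$, estimate the first two factors in $L^2$ and the others in $L^\infty$. This gives the bound $C\om^e$, where
\[
e=(a_1-N)_++(a_2-N)_++\sum_{i\ge3}(a_i+1-N)_+.
\]
If $k\le N+1$ then $e=0$. If $k\ge N+2$ then $e\le2k-3-2N$. This is clear when $a_3<N$, and otherwise $e\le2k-1-3N$. The second term of $I_k$ is $O(\om^{2(k-1-N)_+})$. Hence $I_k(\Omega_\om)=O(\om^{2(k-N)_+})$, and (C2) for $\wt\Omega_\om$ follows by induction on $k$, starting from (C1).

For both sequences and $k=N+2+l$, $l\ge0$, we now have
\[
\frac{I_k}{2\eps^2\om^{2k}}=\|(D/\om)^l\psi\|^2+O(\om^{-2}).
\]
The case $l=0$ and the second difference over $l=0,1,2$ give (C3) for $\wt\Omega_\om$.

By (C3), $(D/\om)^l\psi=\psi+O_{L^2}(\om^{-1})$ for $l\le2$, and an integration by parts gives $\int\kappa^2\psi^2=O(\om^{-1})$. Therefore, for $l=1,2,3$,
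\[
\frac{I_k}{2\eps^2\om^{2k}}=\|(D/\om)^l\psi\|^2+\beta_k\om^{-2}\int\kappa^2|\psi|^2ds+O(\om^{-3}).
\]
The last assertion follows, since $\mathcal K_\theta(\psi)$ is a linear combination of these three squared norms with coefficients $O(\om^2)$.
\end{proof}

The next result is proved in Section \ref{sec:trace}.

\begin{proposition}[The weighted moments of the curvature]\label{prop:moments}
If two corrugated sequences are isospectral then, for every integer $j\ge0$,
\[
\int_{\partial\Omega_\om}\kappa^j|\psi|^2ds-\int_{\partial\wt\Omega_\om}\wt\kappa^j|\wt\psi|^2ds\to0 .
\]
\end{proposition}

\section{Recovering the boundary curves (proof of Theorem \ref{thm:curves})}\label{sec:curves}

For $\Omega\in\mathcal M$, label the boundary curves $\Gamma_1,\dots,\Gamma_r$ so that their lengths satisfy $L_1>\dots>L_r$. Let $\mu_i$ be the push-forward of $ds/L_i$ under $\kappa|_{\Gamma_i}$. By Theorem \ref{thm:melrose}, every domain isospectral to $\Omega$ also has $r$ boundary curves.

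We say that $\Omega\in\mathcal M$ has property $(P_m)$ if the curves of every isospectral $\wt\Omega$ can be labelled so that
\begin{itemize}
\item $\wt L_i=L_i$ and $\wt\mu_i=\mu_i$ for all $i$, and
\item for $i\le\min(m,r)$, the functions $\wt\kappa|_{\wt\Gamma_i}$ and $\kappa|_{\Gamma_i}$ agree after a substitution $s\mapsto\pm s+c$.
\end{itemize}

\begin{proposition}[The response to a corrugation]\label{prop:response}
Let $\cG\subset\mathcal M$ be residual, let $\Omega\in\cG^*$, and let $\wt\Omega$ be isospectral to $\Omega$. Given $j$ and $\phi\in H^1(\Gamma_j)$, there exist $\wt\phi\in H^1(\partial\wt\Omega)$ and a real, locally constant function $\tau$ on $\partial\wt\Omega$ such that
\begin{align}
\int_{\partial\wt\Omega}F(\wt\kappa)|\wt\phi|^2ds&=\int_{\Gamma_j}F(\kappa)|\phi|^2ds&&\text{for all bounded Borel }F,\label{eq:law}\\
\|(D+\tau-\theta)\wt\phi\|&\le\|(D-\theta)\phi\|&&\text{for all }\theta\in\R.\label{eq:kinetic}
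\end{align}
If every domain in $\cG$ has property $(P_{j-1})$, then in addition $\tau=0$ on $\wt\Gamma_j$, and $\wt\phi=0$ on $\wt\Gamma_i$ for $i<j$.
\end{proposition}

\begin{proof}
Assume first that $\phi$ is a trigonometric polynomial. Let $B$ be a small $C^{10}$ neighbourhood of $\wt\Omega$. The neighbourhood of $\Omega$ in Lemma \ref{lem:baire} contains a $C^N$ ball for some $N\ge100$. Let $\om=2\pi n/L_j$ with $n\in\mathbb N$, and set
\[
f_\om:=-2\eps\om^{-2}\Re(e^{i\om s}\phi)\ \text{ on }\Gamma_j,\qquad f_\om:=0\ \text{ on the other curves}.
\]
Then $f_\om\to0$ in $C^N$. So, for large $n$, there exists $\Omega_\om=\Omega[f_\om+e_\om]\in\cG$, with $\|e_\om\|_{C^n}\le e^{-n}$, that is isospectral to some $\wt\Omega_\om\in B$.

We identify circles of nearby lengths by linear rescaling. By \eqref{eq:linear}, the lengths of the curves of $\Omega_\om$ are $L_i+O(\eps)$. Its curvature is $\kappa+f_\om''$, up to an error whose $k$th derivative is $O(\eps\om^{k-2})$ for every $k$. Hence
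\[
\psi=(D/\om)^{N+4}(e^{i\om s}\phi)+O_{H^3_\om}(\om^{-2}).
\]
Thus $\Omega_\om$ is corrugated, $|\psi|^2\to|\phi|^2$ in $L^1$, and $\mathcal K_\theta(\psi)\to\|(D-\theta)\phi\|^2$. Lemma \ref{lem:heat} and Proposition \ref{prop:moments} therefore apply.

On each curve of $\wt\Omega_\om$, let $\wt\om$ be a Fourier frequency nearest to $\om$. The functions $e^{-i\wt\om s}\wt\psi$ are bounded in $H^1$. Pass to a subsequence along which they converge uniformly to some $\wt\phi$, the numbers $\wt\om-\om$ converge to some $\tau$, and the lengths and curvatures converge uniformly. With these limiting lengths and curvatures in place of those of $\wt\Omega$, Proposition \ref{prop:moments} gives \eqref{eq:law} for polynomials $F$, and hence for all $F$. At the frequency $\om+\zeta$, with $\zeta$ bounded, the multiplier in $\mathcal K_\theta$ is $\zeta-\theta+o(1)$. Lemma \ref{lem:heat} and Fatou's lemma then give \eqref{eq:kinetic}.

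Suppose that every domain in $\cG$ has property $(P_{j-1})$. The labelling by length is stable under small perturbations. The $j$th curve of $\wt\Omega_\om$ has length $L_j+O(\eps)$, so $\tau=0$ on it. For $i<j$, the norms of $\wt\psi$ and $\psi$ on the $i$th curves are equal, and so tend to zero.

Finally, $|\tau|$ is at most $\pi$ divided by the length of the curve, and then \eqref{eq:law} and \eqref{eq:kinetic} bound $\wt\phi$ in $H^1$ independently of $B$. We can therefore pass to the limit twice more, first shrinking $B$ to $\wt\Omega$, and then approximating a general $\phi$ in $H^1$.
\end{proof}

Define $\cG_0:=\mathcal M^*$ and $\cG_j:=\cG_{j-1}^*$ for $j\ge1$.

\begin{lemma}[Matching the curves]\label{lem:P0}
Every $\Omega\in\cG_0$ has property $(P_0)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:response} with $\phi=1$ on $\Gamma_j$. By \eqref{eq:kinetic} with $\theta=0$, the function $|\wt\phi|$ is locally constant. So \eqref{eq:law} gives $\mu_j=\sum_ip_{ji}\wt\mu_i$ with $p_{ji}\ge0$.

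Let $v_i$ be the maximum of $\wt\kappa$ on $\wt\Gamma_i$. Then $\wt\mu_i([v_i-t,v_i+t])\ge c\sqrt t$ for small $t$. On the other hand, $\mu_j([v-t,v+t])=O(t)$ unless $v$ is a critical value of $\kappa|_{\Gamma_j}$. By (M1), for each $i$ there is therefore at most one $j$ with $p_{ji}>0$. For each $j$ there is at least one such $i$, and both domains have $r$ curves. After relabelling, $\mu_j=\wt\mu_j$. The means of these measures are $\pm2\pi/L_j$ and $\pm2\pi/\wt L_j$, so the lengths agree.
\end{proof}

\begin{lemma}[Identifying the next curve]\label{lem:Pj}
Every $\Omega\in\cG_j$ has property $(P_j)$.
\end{lemma}

\begin{proof}
We argue by induction, so that the last part of Proposition \ref{prop:response} is available. We may assume that $1\le j\le r$ and, after a dilation, that $L_j=2\pi$.

Step 1: the shorter curves. Let $\wt\phi$ be the response to some $\phi\in H^1(\Gamma_j)$, and let $i>j$. The maximum of $\wt\kappa$ on $\wt\Gamma_i$ is a critical value of $\kappa|_{\Gamma_i}$, and so is not one of $\kappa|_{\Gamma_j}$. The comparison of $\sqrt t$ with $t$ in the previous proof, applied to \eqref{eq:law}, shows that $\wt\phi$ vanishes where this maximum is attained. The Dirichlet Poincar\'e inequality on an interval of length $L_i$ then gives
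\begin{equation}\label{eq:short}
\|(D+\tau-\theta)\wt\phi\|^2_{L^2(\wt\Gamma_i)}\ge(\pi/L_i)^2\|\wt\phi\|^2_{L^2(\wt\Gamma_i)},\qquad\text{where }(\pi/L_i)^2>\tfrac14 .
\end{equation}

Step 2: an arc. We regard the curvatures of $\Gamma_j$ and $\wt\Gamma_j$ as functions $\kappa,\wt\kappa$ on $\R/2\pi\Z$, with the maximum of $\kappa$ at $0$. Choose $v_0<\kappa(0)$ so that, for $v\in[v_0,\kappa(0))$, the set $A_v:=\{\kappa>v\}$ is a short arc $(c_v-w_v,c_v+w_v)$. The set $\wt A_v:=\{\wt\kappa>v\}$ has the same measure, since $\wt\mu_j=\mu_j$.

Take $\phi=1+e^{i(s-c_v)}$ and $\theta=1/2$, so that $\|(D-\theta)\phi\|^2=\frac14\|\phi\|^2$. By \eqref{eq:law}, \eqref{eq:kinetic}, and \eqref{eq:short}, $\wt\phi$ is supported on $\wt\Gamma_j$ and is a combination of $1$ and $e^{is}$. Thus $|\wt\phi|^2=2+2a\cos(s-\wt c_v)$ for some $a\in[0,1]$ and some $\wt c_v$. By \eqref{eq:law}, for all $u\in[v_0,\kappa(0))$,
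\begin{equation}\label{eq:arc}
a\int_{\wt A_u}\cos(s-\wt c_v)\,ds=2\sin(w_u)\cos(c_u-c_v).
\end{equation}
Among sets of measure $2w_v$, the integral of $\cos(s-\wt c_v)$ is at most $2\sin w_v$, with equality only for the arc centred at $\wt c_v$, up to null sets. Taking $u=v$, we find that $a=1$ and that $\wt A_v$ is this arc.

Now \eqref{eq:arc} reads $\cos(\wt c_u-\wt c_v)=\cos(c_u-c_v)$. So one isometry of the circle takes every $\wt c_v$ to $c_v$. After this substitution, $\wt A_v=A_v$ up to null sets. Integrating in $v$ gives $(\wt\kappa-v_0)_+=(\kappa-v_0)_+$. Hence $h:=\kappa-\wt\kappa$ vanishes on $A_{v_0}$. We regard $h$ as a function on $\R$ supported in $(0,2\pi)$.

Step 3: the whole curve. Fix $v$ and $0<t<1/4$. Let $\phi>0$ be the ground state of $D^2-t1_{A_v}$ on the circle, with eigenvalue $-k^2$, where $0<k^2\le t$. By \eqref{eq:law} and \eqref{eq:kinetic},
\[
\|(D+\tau)\wt\phi\|^2-t\int_{\partial\wt\Omega}1_{\{\wt\kappa>v\}}|\wt\phi|^2ds\le-k^2\|\wt\phi\|^2.
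\]
The shorter curves contribute non-negatively to the left-hand side, by \eqref{eq:short}. On $\wt\Gamma_j$ the quadratic form is that of $D^2-t1_{A_v}$, by Step 2. Therefore $\wt\phi$ is supported on $\wt\Gamma_j$, and $|\wt\phi|=\phi$ there. Then \eqref{eq:law} gives $\int h\phi^2=0$, that is,
\[
\int_\R h(s)\cosh^2\big(k(s-c_v-\pi)\big)\,ds=0 .
\]
This holds for a sequence $k\to0$, and so for all $k\in\mathbb C$. Hence the even moments of $h$ about $c_v+\pi$ vanish, and $h$ is odd about this point. Since $\kappa'''(0)\ne0$, the centre $c_v$ is not constant in $v$. A function that is odd about two different points is periodic. As $h$ has compact support, $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $\Omega\in\bigcap_j\cG_j$ and let $\wt\Omega$ be isospectral to it. By $(P_r)$ and the Frenet equations, each $\wt\Gamma_i$ is congruent to $\Gamma_i$. The sign of $\int\kappa$ shows that the outer curves correspond. After an isometry making the outer curves equal, $\wt\Omega$ is a rearrangement of $\Omega$.
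\end{proof}

\section{The resolvent trace near the Bragg frequency (proof of Proposition \ref{prop:moments})}\label{sec:trace}

Let $T_p(\Omega,z):=\sum_n(E_n-z)^{-p}$. Fix $p:=4N+30$ and $0<\delta\le1/100$. For $\om^{1/3+\delta}\le Y\le2\om^{1/3+\delta}$, set
\[
\lambda:=\tfrac12\om+iY,\qquad z:=\lambda^2,\qquad\varrho:=(\om Y)^{1/2},\qquad\vartheta:=\om^2\varrho^{-3}\le\om^{-3\delta/2}.
\]

\begin{proposition}[Trace asymptotics]\label{prop:trace}
There exist non-zero constants $C_j$, depending only on $j$ and $p$, such that for every corrugated sequence and all sufficiently large $J$,
\[
T_p(\Omega_\om,z)=S\Big(\sum_{j=0}^JC_j\vartheta^j\int_{\partial\Omega_\om}\kappa^j|\psi|^2ds+O(\om^{-1/12})\Big),\qquad S:=\eps^2\om^{-4}\varrho^{2-2p}Y .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:moments} using Proposition \ref{prop:trace}]
Let $d_j$ be the difference of the $j$th moments. Then $\sum_{j\le J}C_j\vartheta^jd_j=O(\om^{-1/12})$. Take $J+1$ fixed values of $Y\om^{-1/3-\delta}$ and invert a Vandermonde matrix. This gives $d_j=O(\om^{3\delta j/2-1/12})$, which tends to zero if $\delta$ is small in terms of $j$.
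\end{proof}

The rest of this section proves Proposition \ref{prop:trace}. We call an error \emph{negligible} if it is $O(\om^{-1/12}S)$. By the choice of $p$, an error $O(\om^{8-2p})$ is negligible.

\subsection{Separating the corrugation}

Let $\Xi:=\om^{9/10}$, $\eta:=\Xi^{-N}$, and $\Pi:=1_{\{|D|>\om/2\}}$.

\begin{lemma}[A smoothed domain]\label{lem:smooth}
We can write $\Omega_\om=\Omega^\flat[f]$, where $\|f\|_{C^k}\le C_k\eta\om^k$ for all $k$. The curvature $\kappa^\flat$ of $\Omega^\flat$ is bounded in $C^{50}$ and satisfies $\|\kappa^\flat\|_{C^k}\le C_k\Xi^k$. The lengths of corresponding curves differ by $O(\eta\om)$. If these curves are identified by linear rescaling, then $\kappa^\flat=\kappa+O(\om^{-1})$ and
\begin{equation}\label{eq:fpsi}
\Pi f=-\eps\om^{-2}\big(\psi+\overline\psi+O_{H^1_\om}(\om^{-1})\big).
\end{equation}
\end{lemma}

\begin{proof}
By (C2), the Frenet equations, and the product estimate in Sobolev spaces, $\|\gamma^{(k+2)}\|\le C_k\om^{(k-N)_+}$. Let $\gamma^\flat:=1_{\{|D|\le\Xi\}}\gamma$ and $\gamma^\sharp:=\gamma-\gamma^\flat$. Then
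\[
\|\gamma^\flat\|_{C^k}\le C_k\Xi^{(k-N)_+},\qquad\|\gamma^\sharp\|_{C^k}\le C_k\eta\om^k,\qquad|(\gamma^\flat)'|=1+O(\eta\om).
\]
Let $\Omega^\flat$ be bounded by the curves $\gamma^\flat$. Writing $\gamma$ in its collar coordinates gives all the assertions except \eqref{eq:fpsi}. It also gives
\[
f=u+O_{C^1}(\eta^2\om^3),\qquad u:=\gamma^\sharp\cdot(\gamma^\flat)'^\perp .
\]

Expand $\kappa=\gamma''\cdot\gamma'^\perp$. The difference $\kappa-u''$ has three parts. The first has frequencies at most $2\Xi$. The second is linear in $\gamma^\sharp$ and $(\gamma^\sharp)'$, with bounded coefficients of frequency at most $\Xi$. The third is $O(\eta^2\om^3)$. Hence
\[
\|\Pi(\kappa-u'')\|\le C\|1_{\{|D|>\om/4\}}\gamma'\|+C\eta^2\om^3\le C\eps/\om,
\]
and so $\Pi f=-D^{-2}\Pi\kappa+O_{H^1_\om}(\eps\om^{-3})$. The positive-frequency part of $D^{-2}\Pi\kappa$ is $\eps\om^{-2}(\om/D)^{N+4}\Pi\psi$. Since $\|(D-\om)\psi\|\le C$, \eqref{eq:fpsi} follows.
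\end{proof}

From now on we work on $\partial\Omega^\flat$, and write $s$ and $\kappa$ for its arclength and curvature. Let $\Lambda(z)$ be its Dirichlet-to-Neumann map (see Appendix \ref{app}), and let $M:=\Lambda+\kappa/2$.

\begin{lemma}[Second-order expansion in $f$]\label{lem:taylor}
Up to a negligible error,
\[
T_p(\Omega_\om,z)=T_p(\Omega^\flat,z)+\frac1{(p-1)!}\tr\partial_z^p\big(fM+\tfrac12fMfM\big).
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:hadamard}, the right-hand side is the second-order Taylor polynomial of $t\mapsto T_p(\Omega^\flat[tf],z)$, evaluated at $t=1$.

Extend $f\nu$ to a vector field $X$ with $\|X\|_{C^1}\le C\eta\om$, and pull the eigenvalue problem back by $x\mapsto x+tX(x)$. It becomes a pencil $A_t-zB_t:H^1_0\to H^{-1}$ that is holomorphic in $t$, with $A_t-A_0$ and $B_t-I$ of relative size $O(|t|\eta\om)$. Put the norm $(\|\nabla u\|_{L^2}^2+|z|\|u\|_{L^2}^2)^{1/2}$ on $H^1_0$. By self-adjointness, $(A_0-z)^{-1}$ then has norm at most $C|z|/\Im z\le C\om$. The same bound holds for $(A_t-zB_t)^{-1}$ when $|t|\le c/(\eta\om^2)$.

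The embedding $H_0^1\subset L^2$ lies in the Schatten class of order four, uniformly, so $|T_4|\le C\om^4$ on this disc. By Cauchy's estimate, the Taylor remainder for $T_4$ at $t=1$ is $O(\om^{10}\eta^3)$. This holds uniformly on a disc of radius $c\varrho^2$ about $z$. Differentiating $p-4$ times in $z$ gives the remainder $O(\om^{10}\eta^3\varrho^{8-2p})$ for $T_p$. This is negligible since $N\ge100$.
\end{proof}

\subsection{A parametrix for the Dirichlet-to-Neumann map}

Let $y\in[0,y_0]$ be the distance to the boundary, with $y_0$ small and fixed, and let $b:=1-\kappa y$. If $(\Delta+z)u=0$, then $w:=b^{1/2}u$ satisfies
\[
\partial_y^2w=(A+q-z)w,\qquad A(y):=b^{-1/2}Db^{-1}Db^{-1/2},\qquad q:=-\frac{\kappa^2}{4b^2}.
\]
Let $M_0:=(A-z)^{1/2}$, with positive real part. Define $M_j(y)$ for $j\ge1$ by
\begin{equation}\label{eq:riccati}
M_0M_j+M_jM_0=\partial_yM_{j-1}-\sum_{0<l<j}M_lM_{j-l}+\delta_{j2}\,q .
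\end{equation}
Set $M^J:=\sum_{j\le J}M_j$.

\begin{lemma}[Accuracy of the parametrix]\label{lem:parametrix}
Given $K$, if $J$ is sufficiently large then $M-M^J(0)$ is $O(\om^{-K})$ as an operator $H^{-4}\to L^2$ and as an operator $L^2\to H^4$. This holds uniformly on a disc of radius $c\varrho^2$ about $z$.
\end{lemma}

\begin{proof}
Step 1: bounds on the $M_j$. Write $\cO(m)$ for the operators that are uniformly bounded $H^k_\om\to H_\om^{k-m}$ for every $k$. By Lemma \ref{lem:smooth}, these spaces can equivalently be defined using $1+A(y)/\om^2$. For real $\xi$, the number $\rho=(\xi^2-z)^{1/2}$ lies in the fourth quadrant, and
\begin{equation}\label{eq:rho}
|\rho|\ge c\varrho\langle\xi/\om\rangle,\qquad\Re\rho\ge c\varrho^2\langle\xi/\om\rangle/|\rho|\ge c'Y .
\end{equation}
With $\zeta=e^{i\pi/4}$, the solution of $M_0Z+ZM_0=X$ is
\[
Z=\zeta\int_0^\infty e^{-t\zeta M_0}Xe^{-t\zeta M_0}\,dt .
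\]
By the spectral theorem, $\int_0^\infty\||M_0|^{1/2}e^{-t\zeta M_0}v\|^2dt\le\|v\|^2$, and the same holds for the adjoint. Therefore
\begin{equation}\label{eq:sylvester}
X\in\cO(m)\ \Longrightarrow\ Z\in|M_0|^{-1/2}\cO(m)|M_0|^{-1/2}\subset\varrho^{-1}\cO(m-1).
\end{equation}

Differentiate $M_0^2=A-z$ and \eqref{eq:riccati} $k$ times in $y$. We have $\partial_y^kA\in\om^2\cO(2)$ and $\partial_y^kq\in\cO(0)$, while $\om^2=\vartheta\varrho^3$ and $\vartheta\varrho\ge1$. By induction on $j$ and then on $k$, for $(j,k)\ne(0,0)$ the operator $Z=\partial_y^kM_j$ solves an equation of the above form with $X\in\varrho^2\vartheta^j(\vartheta\varrho)^k\cO(2-j)$. Hence
\[
\partial_y^kM_j\in\varrho\,\vartheta^j(\vartheta\varrho)^k\,\cO(1-j).
\]
It follows that
\[
\mathcal E:=A+q-z+\partial_yM^J-(M^J)^2\in\varrho^2\vartheta^{J+1}\cO(1-J).
\]
For $j\ge1$, the first inclusion in \eqref{eq:sylvester} and the second bound in \eqref{eq:rho} give $|\langle M_jv,v\rangle|\le C\vartheta\Re\langle M_0v,v\rangle$. Thus $\Re M^J\ge cY$ for large $\om$.

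Step 2: comparison with a true solution. Let $u$ have smooth boundary value $u_0$, and let $v:=(\partial_y+M^J)w$. Then $v(0)=(M^J(0)-M)u_0$ and $(\partial_y-M^J)v=\mathcal Ew$. By Step 1,
\[
\|v(0)\|\le e^{-cYy_0}\|v(y_0)\|+\int_0^{y_0}\|\mathcal Ew\|\,dy .
\]
The resolvent has norm at most $1/\Im z$, and the dilated domains $\om\Omega^\flat$ have uniformly bounded $C^\infty$ geometry. Tangential and interior elliptic regularity, together with duality, therefore give
\[
\|w\|_{L^2((0,y_0);H^{-4})}+\|v(y_0)\|\le C\om^{C_0}\|u_0\|_{H^{-4}},
\]
with $C_0$ independent of $J$. The first bound follows on taking $J$ large. The second follows by transposition, since $M$ and $M^J$ equal their transposes.
\end{proof}

We now abbreviate $M_j(0)$ to $M_j$. The embeddings $H^{k+2}\subset H^k$ on the boundary are trace class. So, by Lemma \ref{lem:parametrix} and Cauchy's estimate, we may replace $M$ by $M^J$ in all the traces below, with an error $O(\om^{-2p})$.

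\subsection{The terms of the parametrix}

At $y=0$ we have $M_0=\rho(D)$, where
\[
\rho(\xi):=-i(\lambda-\xi)^{1/2}(\lambda+\xi)^{1/2}
\]
and the square roots are cut along the negative imaginary axis. This formula extends $\rho$ to an even, non-vanishing, holomorphic function on a cut plane. A sum $\rho(\xi)+\rho(\xi')$ never vanishes there, because its vanishing would imply $\xi=\pm\xi'$.

Solving \eqref{eq:riccati}, or one of its $y$-derivatives, amounts to dividing the $(\xi,\xi')$ Fourier matrix entry by $\rho(\xi)+\rho(\xi')$. Hence, for $j\ge1$, $M_j$ is a finite sum of \emph{terms} with matrix entries
\[
\sum_{\xi_1,\dots,\xi_{l-1}}R(\xi_0,\dots,\xi_l)\prod_{m=1}^l\widehat a_m(\xi_{m-1}-\xi_m).
\]
Here each $a_m$ is a polynomial in $\kappa,\kappa',\kappa''$. The function $R$ is a monomial of degree $n$ divided by a product of $e$ factors $\rho(\xi_m)+\rho(\xi_{m'})$, and
\begin{equation}\label{eq:degrees}
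e\le3j-1,\qquad n-e\le1-j .
\end{equation}
Indeed, the induction in Step 1 above gives $e\le3j+2k-1$ and $n-e\le1-j$ for $\partial_y^kM_j$. We regard $M_0$ as a single term with $R=\rho$, $n=0$, and $e=-1$.

Call a term \emph{principal} if both bounds in \eqref{eq:degrees} are equalities. For a principal term, $R(\xi,\dots,\xi)=c_R\,\xi^{2j}\rho^{1-3j}$ for a constant $c_R$. In the induction, equality occurs only for terms built entirely from the leading part $2\kappa D^2$ of $\partial_yA(0)$. So the sum of $R(\xi,\dots,\xi)\prod a_m$ over the principal terms is found by solving the scalar version of \eqref{eq:riccati}, with $A=\xi^2(1+2\kappa y)$ and $q=0$. The result is
\begin{equation}\label{eq:rj}
r_j(\kappa\xi^2)^j\rho^{1-3j},\qquad r_0=1,\qquad2r_j=(4-3j)r_{j-1}-\sum_{0<l<j}r_lr_{j-l}.
\end{equation}
Thus $r_1=1/2$ and, by induction, $(-1)^{j-1}r_j>0$ for all $j\ge1$.

Now expand $\tr\partial_z^p(aM_j)$, for a smooth function $a$, and $\tr\partial_z^p(fM_{j_1}fM_{j_2})$ in Fourier series on a curve of length $L$. Each is a sum over frequencies of the coefficient functions that add up to zero. Each summand is the product of the Fourier coefficients and a factor
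\[
\Sigma:=\sum_{\xi\in(2\pi/L)\Z}\partial_z^p\mathbf R(\xi+\alpha_0,\xi+\alpha_1,\dots),
\]
where $\mathbf R$ is $R$ or a product $R_1R_2$, and the \emph{shifts} $\alpha_m$ are partial sums of the frequencies.

The factor $\Sigma$ is polynomially bounded in $\om$ and the shifts. By Lemma \ref{lem:smooth}, frequencies of the $a_m$ larger than $\om^{19/20}$ therefore contribute $O(\om^{-\infty})$, and we discard them. The shifts belonging to one factor $R$ then form a \emph{cluster} of diameter $O(\om^{19/20})$.

\begin{lemma}[Estimates for $\Sigma$]\label{lem:sums}
\

(a) If all the shifts lie in an interval of length $3\om/4$, then $|\Sigma|\le C\om^{3-2p}$. This holds with any integer at least $4$ in place of $p$.

(b) If the two clusters are at distance $\beta$, then $|\Sigma|\le C(\om+\beta)\varrho^{1-2p}Y$.

(c) Suppose that one cluster lies within $C\om^{1/4}$ of $0$ and the other within $C\om^{1/4}$ of $-\om$. If both terms are principal and $j=j_1+j_2$, then
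\[
\Sigma=L\varrho^{2-2p}Y\bigg(\frac{c_j\,c_{R_1}c_{R_2}\,\vartheta^j}{\Gamma(\frac{3j_1-1}2)\Gamma(\frac{3j_2-1}2)}+O(\om^{-1/12})\bigg),
\]
where $c_j\ne0$ depends only on $j$ and $p$. Otherwise only the error term is present.
\end{lemma}

\begin{proof}
In the strip $|\Im\xi|\le Y/2$ both $\lambda\pm\xi$ have imaginary part at least $Y/2$, and so $\Re\rho\ge Y/2$. By Poisson summation, in (a) and (c) we may replace the sum by $\frac L{2\pi}\int_\R d\xi$, with an error $O(\om^{-\infty})$.

(a) Translate so that $|\alpha_m|\le3\om/8$, and rotate the contour clockwise onto the imaginary axis. No cut is crossed. On the new contour $\Re(\lambda\pm(\xi+\alpha_m))\ge\om/8$. Hence $\Re(i\rho)\ge\om/8$ for each value of $\rho$, and $i\rho\sim|\xi|$ for $|\xi|\gg\om$. All the denominators are therefore comparable to $\om+|\xi|$. By \eqref{eq:degrees} the integrand is $O((\om+|\xi|)^{2-2p})$, which gives the bound.

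(b) For real arguments the values of $\rho$ lie in one quadrant, so there is no cancellation in the denominators. Let $m_l\ge c\varrho$ be the smallest value of $|\rho|$ on the $l$th cluster. By \eqref{eq:degrees}, $|\partial_z^kR_l|\le Cm_l^{1-2k}$. So the summand is at most $C\max(m_1,m_2)\min(m_1,m_2)^{1-2p}$. The bound follows since $|m_1-m_2|\le C(\om+\beta)$ and $\sum_\xi|\rho(\xi+\alpha)|^{-k}\le C\varrho^{-k}Y$ for $k\ge4$.

(c) Rotate the contour to $\xi=\om/2+x$ with $x\in e^{-i\pi/4}\R$. Again no cut is crossed, because $\om^{1/4}\ll Y$. On this contour every value of $\rho$ has modulus comparable to
\[
m:=(Y+|x|)^{1/2}(\om+|x|)^{1/2},
\]
and the values within one cluster agree up to a factor $1+O(\om^{1/4}/Y)$. By \eqref{eq:degrees} the integrand is $O(m^{2-2p})$, and the integral of this bound is $O(\varrho^{2-2p}Y)$.

Relative to this size, moving the shifts to exactly $0$ and $-\om$ costs $O(\om^{1/4}/Y)=O(\om^{-1/12})$. A non-principal term gains a factor $m/(\om+|x|)$, and so has relative size $O((Y/\om)^{1/2})$.

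For principal terms, carry out the differentiation in $z$. Then replace $\xi^2$ and $(\xi-\om)^2$ by $\om^2/4$, and replace $\rho(\xi)^2$ and $\rho(\xi-\om)^2$ by $-i\om(Y+ix)$ and $-i\om(Y-ix)$. The relative error is $O(Y/\om)$. After rotating the contour back, the integral becomes
\[
(\om^2/4)^j(-i\om)^{1-3j/2}(i\om)^{-p}\int_\R\partial_Y^p\big[(Y+ix)^{-b_1}(Y-ix)^{-b_2}\big]dx,\qquad b_l:=\tfrac12(3j_l-1).
\]
By Cauchy's beta integral and analytic continuation in $b_1$ and $b_2$, the last integral is
\[
2\pi(-2)^p\,\frac{\Gamma(p-2+3j/2)}{\Gamma(b_1)\Gamma(b_2)}\,(2Y)^{2-p-3j/2}.
\]
Collecting the powers of $\om$ and $Y$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
We evaluate the three terms in Lemma \ref{lem:taylor}. By Part (a) of Lemma \ref{lem:sums},
\[
|\tr(a\,\partial_z^kM)|\le C\|a\|_{L^\infty}\om^{3-2k}\quad\text{for }4\le k\le p.
\]
So the term linear in $f$ is negligible. With $a=x\cdot\nu$, \eqref{eq:dilation} gives $T_k+zT_{k+1}=O(\om^{3-2k})$ for $\Omega^\flat$. Since $T_4=O(1)$, induction gives $T_p(\Omega^\flat,z)=O(\om^{8-2p})$, which is also negligible.

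In the quadratic term we make four successive replacements.
\begin{enumerate}
\item Replace both factors $f$ by $\Pi f$. The error is $O(\om^{3-2p})$, by Part (a).
\item Replace $\Pi f$ by $-\eps\om^{-2}(\psi+\overline\psi)$. The error is $O(S/\varrho)$, by Part (b), \eqref{eq:fpsi}, and the Cauchy--Schwarz inequality.
\item Discard frequencies of the $a_m$ larger than $\om^{1/4}$. The error is $O(S/\varrho)$, by Part (b) and the $C^{50}$ bound on $\kappa$.
\item Discard the summands in which a frequency of $\psi$ differs from $\om$ by more than $C\om^{1/4}$, with $C$ large. In these summands both frequencies of $\psi$ differ from $\om$ by at least $\om^{1/4}$. Since $\|(D-\om)\psi\|\le C$, the error is $O(S\om^{1/2}/\varrho)$.
\end{enumerate}
All these errors are negligible, because $\varrho\ge\om^{2/3}$.

In the remaining summands one factor is $\psi$ and the other is $\overline\psi$, in either order, and Part (c) applies. Its main term does not depend on the shifts. Up to a negligible error we may therefore restore the discarded frequencies in it, and the sum of $L$ times the Fourier coefficients becomes $\int|\psi|^2\prod a_m\,ds$. Terms with $j>J$ are negligible for large $J$. By \eqref{eq:rj} we obtain the stated formula, with
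\[
C_j=\frac{c_j}{(p-1)!}\sum_{j_1+j_2=j}\frac{r_{j_1}}{\Gamma(\frac{3j_1-1}2)}\,\frac{r_{j_2}}{\Gamma(\frac{3j_2-1}2)}.
\]
Lemma \ref{lem:smooth} allows us to transfer the integrals from $\partial\Omega^\flat$ to $\partial\Omega_\om$. Finally, since $\Gamma(-1/2)<0$, the ratio $r_l/\Gamma(\frac{3l-1}2)$ has sign $(-1)^{l-1}$ for every $l\ge0$. All the summands in $C_j$ thus have the same sign, and $C_j\ne0$.
\end{proof}

\section{Recovering the positions of the holes (proof of Theorem \ref{thm:holes})}\label{sec:holes}

Let $u_n$ be real orthonormal Dirichlet eigenfunctions, and set
\[
K_\Omega(t,x):=\sum_ne^{-tE_n}(\partial_\nu u_n(x))^2,\qquad x\in\partial\Omega .
\]
For a function $F$ of $t>0$, let $\rate F:=\limsup_{t\to0}t\log|F(t)|$. If two functions have different rates, then the rate of their sum is the larger of the two. So functions with distinct finite rates are linearly independent.

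\begin{lemma}[The first echo from a hole]\label{lem:echo}
Let $\Omega=\Omega^+\setminus H$, where $\Omega^+\in\cD$ and $H$ is a non-empty union of holes of $\Omega$. Let $x\in\partial\Omega^+$ and $d:=\dist(x,H)$. Then
\[
\rate\big(K_{\Omega^+}(\cdot,x)-K_\Omega(\cdot,x)\big)\le-d^2 .
\]
Equality holds if, for some nearest point $y\in H$, the segment $(x,y]$ lies in $\Omega^+$ and is transversal to the boundary at $x$.
\end{lemma}

\begin{proof}
By finite speed of propagation, the tempered distributions $\sum_n\cos(\sigma\sqrt{E_n})(\partial_\nu u_n(x))^2$ for $\Omega$ and $\Omega^+$ agree for $|\sigma|<2d$. Pairing their difference with $(4\pi t)^{-1/2}e^{-\sigma^2/4t}$ gives the inequality.

Let $k_\Omega(t,\cdot)$ be the normal derivative at $x$ of the Dirichlet heat kernel. Then $K_\Omega(2t,x)=\int_\Omega k_\Omega(t,\cdot)^2$, and $0\le k_\Omega\le k_{\Omega^+}$ by the maximum principle. Hence
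\[
K_{\Omega^+}(2t,x)-K_\Omega(2t,x)\ge\int_Hk_{\Omega^+}^2\ge cQ(t)^2,\qquad Q(t):=\int_Hk_{\Omega^+}(t,\cdot).
\]
Suppose that the rate is less than $-d_1^2$ for some $d_1>d$. Then $Q(t)\le Ce^{-d_1^2/4t}$. The function $V:=(\mu^2-\Delta_{\Omega^+})^{-1}1_H\ge0$ therefore satisfies
\begin{equation}\label{eq:Vupper}
\partial_\nu V(x)=\int_0^\infty e^{-\mu^2t}Q(t)\,dt\le Ce^{-d_1\mu}\qquad\text{for }\mu\ge1 .
\end{equation}

We contradict this using the maximum principle three times. First, comparison with a multiple of a bump function gives $V\ge c\mu^{-2}$ on compact subsets of the interior of $H$.

Second, for small $a>0$, the disc of radius $a$ about $x_1:=x+a\nu(x)$ lies in $\Omega^+$. By the assumption on the segment, there is a thin rectangle $\{0\le X_1\le\ell,\ |X_2|\le w\}\subset\Omega^+$, with $\ell\le d+3a$, that has $x_1$ in its interior and its side $X_1=0$ in the interior of $H$. On this rectangle
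\[
V\ge c\mu^{-2}\,\frac{\sinh\mu_1(\ell-X_1)}{\sinh\mu_1\ell}\cos\frac{\pi X_2}{2w},\qquad\mu_1^2:=\mu^2+\frac{\pi^2}{4w^2}.
\]
So $V\ge e^{-(d+4a)\mu}$ on a fixed small disc about $x_1$, for large $\mu$.

Third, in the annulus between the two discs, $e^{-2\mu|\cdot-x_1|}-e^{-2\mu a}$ is a subsolution for large $\mu$. Hence $\partial_\nu V(x)\ge e^{-(d+6a)\mu}$. For small $a$ this contradicts \eqref{eq:Vupper}.
\end{proof}

For a rearrangement $\Omega^g$ and $x\in\partial\Omega$, let $gx$ be the corresponding point of $\partial\Omega^g$, and set
\[
G_t(x):=K_\Omega(t,x)-K_{\Omega^g}(t,gx).
\]

\begin{lemma}[Infinitely many independent conditions]\label{lem:rank}
If $\Omega\in\mathcal M$ and some $g_i\ne\mathrm{id}$, then the functions $G_t$, $t>0$, span an infinite-dimensional space.
\end{lemma}

\begin{proof}
Let $H$ be the union of the holes $H_i$ with $g_i\ne\mathrm{id}$, let $\wt H$ be the union of their images, and let $\Omega^+:=\Omega\cup H$. Then $\Omega^g=\Omega^+\setminus\wt H$. On $\partial\Omega^+$, let $d$ and $\wt d$ be the distances to $H$ and $\wt H$, and let $x_0$ minimise $\min(d,\wt d)$.

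The nearest point to $x_0$ in $H\cup\wt H$ lies on the inward normal, and the segment to it stays in $\Omega^+$. So, for $x$ in a short arc $I$ about $x_0$, every segment from $x$ to a nearest point of $H\cup\wt H$ is nearly normal and stays in $\Omega^+$. By Lemma \ref{lem:echo},
\[
\rate\big(t\mapsto G_t(x)\big)=-\min\big(d(x),\wt d(x)\big)^2\qquad\text{for }x\in I\text{ with }d(x)\ne\wt d(x).
\]
Suppose that the span of the $G_t$ is finite dimensional. Then so is the span of the functions $t\mapsto G_t(x)$, and only finitely many rates occur.

Case 1: $d\ne\wt d$ somewhere on $I$. Then on a subarc the smaller distance is a constant $c>0$, and the nearest point to $x$ is $x+c\nu(x)$. So a parallel curve of this subarc lies in $\partial H$ or in $\partial\wt H$. Since $\kappa$ is not locally constant, we can choose $x$ with $c\kappa(x)\ne1$. This contradicts (M2).

Case 2: $d=\wt d$ on $I$. At almost every $x\in I$ the Lipschitz function $d$ is differentiable, and there any nearest point $y$ satisfies $(y-x)\cdot\gamma'=-d\,\partial_sd$. Together with $|y-x|=d$ and $(y-x)\cdot\nu>0$, this determines $y$. So the nearest points in $H$ and in $\wt H$ coincide.

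Distinct $x$ give distinct $y$, because $x$ lies on the normal line to $\partial H$ at $y$, and this line meets $I$ only once. Hence some $\partial H_i$ and some $g_l(\partial H_l)$, with $g_l\ne\mathrm{id}$, have uncountably many common points. Uncountably many of these are accumulation points, at which the two curves have contact of infinite order.

The fixed points of $g_l$ lie on a line, and by (M1) a line meets $\partial\Omega$ in a finite set. So we can choose a contact point $y$ with $g_l^{-1}y\ne y$. This contradicts (M2) with $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holes}]
Work in a chart about a domain $\Omega_*$ with $r-1$ holes. The parameter $g$ ranges over a manifold of dimension $3(r-1)$. Let $m:=3(r-1)+1$. For positive rationals $t_1,\dots,t_m$, define
\[
F(f,g):=\Big(\sum_ne^{-t_lE_n(\Omega_*[f])}-\sum_ne^{-t_lE_n(\Omega_*[f]^g)}\Big)_{l=1}^m .
\]
By Theorem \ref{thm:hadamard}, a variation of $f$ with normal velocity $v$ changes the $l$th component at the rate $-t_l\int vG_{t_l}\,ds$.

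Suppose that $\Omega_*[f]\in\mathcal M$ is isospectral to $\Omega_*[f]^g$ for a non-trivial $g$. Then $F(f,g)=0$ for every choice of times. By Lemma \ref{lem:rank}, $d_fF(f,g)$ is surjective for some choice. By Lemma \ref{lem:sard}, such $f$ form a meagre set. Countably many charts cover $\cD$, and $\mathcal M$ is residual, so the result follows.
\end{proof}

\appendix

\section{Recap of results about heat invariants and variations of the boundary}\label{app}

\begin{theorem}[Heat invariants]\label{thm:melrose}
The number of boundary curves of $\Omega\in\cD$ is determined by the spectrum. So, for each $k\ge4$, is
\[
I_k=\int_{\partial\Omega}(\kappa^{(k)})^2ds+\beta_k\int_{\partial\Omega}\kappa^2(\kappa^{(k-1)})^2ds+Q_k .
\]
Here $\beta_k$ is a universal constant, and $Q_k$ is a universal linear combination of integrals $\int\kappa^{(a_1)}\cdots\kappa^{(a_l)}ds$ with
\[
l\ge4,\qquad k-1\ge a_1\ge\dots\ge a_l,\qquad a_2\le k-2,\qquad\sum a_i\le2k-2 .
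\]
\end{theorem}

\begin{proof}[References for the proof]
The constant term of the heat trace is $(2-r)/6$ for a domain with $r$ boundary curves \cite{Ka66,MS67}. By \cite{Me83} (see also \cite[\S2]{HZ22}), the coefficient of $t^{k+1/2}$ is a non-zero multiple of $\int(\kappa^{(k)})^2$ plus a universal combination of integrals of monomials in $\kappa,\dots,\kappa^{(k-1)}$ with $\sum(a_i+1)=2k+2$. Averaging this formula over $\Omega$ and its mirror image removes the monomials with an odd number of derivatives. The remaining ones have an even number $l\ge4$ of factors. The only one with $a_2=k-1$ is $\kappa^2(\kappa^{(k-1)})^2$.
\end{proof}

The Dirichlet-to-Neumann map is $\Lambda(z):u|_{\partial\Omega}\mapsto-\partial_\nu u$, where $(\Delta+z)u=0$. For $k\ge1$, $\partial_z^k\Lambda$ is a pseudodifferential operator of order $1-2k$, and
\begin{equation}\label{eq:dtn}
\partial_z^k\Lambda=-k!\sum_n\frac{\partial_\nu u_n\otimes\partial_\nu u_n}{(E_n-z)^{k+1}} .
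\end{equation}

\begin{theorem}[Hadamard's formulas]\label{thm:hadamard}
Let $k\ge4$ and $z\notin\R$. The heat trace and $T_k$ depend smoothly on the domain. Under a deformation with inward normal velocity $v$, their derivatives are
\begin{equation}\label{eq:first}
-t\int_{\partial\Omega}v\,K_\Omega(t,\cdot)\,ds\qquad\text{and}\qquad\frac{\tr(v\,\partial_z^k\Lambda)}{(k-1)!},
\end{equation}
respectively. In particular,
\begin{equation}\label{eq:dilation}
2\,k!\,(T_k+zT_{k+1})=\tr\big((x\cdot\nu)\,\partial_z^k\Lambda\big).
\end{equation}
With $M=\Lambda+\kappa/2$,
\begin{equation}\label{eq:second}
(k-1)!\,\partial_t^2\big|_{t=0}T_k(\Omega[tf],z)=\tr\partial_z^k(fMfM).
\end{equation}
\end{theorem}

\begin{proof}
Smooth dependence follows by pulling back to a fixed domain. The formulas \eqref{eq:first} follow from \eqref{eq:dtn} and Hadamard's formula $\dot E_n=\int v(\partial_\nu u_n)^2ds$, summed over eigenspaces; see, e.g., \cite{He05}. A dilation has $v=x\cdot\nu$ and $\dot E_n=-2E_n$, which gives \eqref{eq:dilation}.

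The normal velocity of $\Omega[tf]$ is $f+O(t^2)$. Pull back its Dirichlet-to-Neumann map by $x\mapsto x+tf\nu$, and fix the boundary value $u_0$. At $t=0$, the derivative of the solution has boundary value $f\Lambda u_0$, and the derivative of the normal is $-f'\gamma'$. On the boundary the equation gives $\partial_\nu^2u=-\kappa\Lambda u_0-u_0''-zu_0$. Hence
\[
\dot\Lambda u_0=\Lambda f\Lambda u_0+\kappa f\Lambda u_0+(fu_0')'+zfu_0 .
\]
The last two terms are annihilated by $\partial_z^k$. Differentiating \eqref{eq:first} therefore shows that the left-hand side of \eqref{eq:second} is $\tr\partial_z^k(f\Lambda f\Lambda+\kappa f^2\Lambda)$. This equals the right-hand side by cyclicity of the trace.
\end{proof}

\begin{thebibliography}{GWW92}

\bibitem[CK26]{CK26} A.~Connes and M.~Khalkhali, \emph{Spectral frontiers}, arXiv:2612.00194.

\bibitem[DH13]{DH13} K.~Datchev and H.~Hezari, \emph{Inverse problems in spectral geometry}, in Inverse problems and applications: inside out II, MSRI Publ. 60, Cambridge University Press, 2013.

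\bibitem[Fo51]{Fo51} M.~K. Fort, Jr., \emph{Points of continuity of semi-continuous functions}, Publ. Math. Debrecen \textbf{2} (1951), 100--102.

\bibitem[GWW92]{GWW92} C.~Gordon, D.~Webb, and S.~Wolpert, \emph{Isospectral plane domains and surfaces via Riemannian orbifolds}, Invent. Math. \textbf{110} (1992), 1--22.

\bibitem[He05]{He05} D.~Henry, \emph{Perturbation of the boundary in boundary-value problems of partial differential equations}, London Math. Soc. Lecture Note Ser. 318, Cambridge University Press, 2005.

\bibitem[HL78]{HL78} H.~Hochstadt and B.~Lieberman, \emph{An inverse Sturm--Liouville problem with mixed given data}, SIAM J. Appl. Math. \textbf{34} (1978), 676--680.

\bibitem[HST26]{HST26} T.~Hu, J.~Shi, and Q.~Tang, \emph{Strictly convex Steklov-isospectral plane domains}, arXiv:2608.10557.

\bibitem[HZ22]{HZ22} H.~Hezari and S.~Zelditch, \emph{One can hear the shape of ellipses of small eccentricity}, Ann. of Math. (2) \textbf{196} (2022), 1083--1134.

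\bibitem[Ka66]{Ka66} M.~Kac, \emph{Can one hear the shape of a drum?}, Amer. Math. Monthly \textbf{73} (1966), no.~4, part II, 1--23.

\bibitem[LU89]{LU89} J.~M. Lee and G.~Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. \textbf{42} (1989), 1097--1112.

\bibitem[Me83]{Me83} R.~B. Melrose, \emph{Isospectral sets of drumheads are compact in $C^\infty$}, MSRI preprint, 1983.

\bibitem[MS67]{MS67} H.~P. McKean and I.~M. Singer, \emph{Curvature and the eigenvalues of the Laplacian}, J. Differential Geom. \textbf{1} (1967), 43--69.

\bibitem[OPS89]{OPS89} B.~Osgood, R.~Phillips, and P.~Sarnak, \emph{Moduli space, heights and isospectral sets of plane domains}, Ann. of Math. (2) \textbf{129} (1989), 293--362.

\bibitem[Uh76]{Uh76} K.~Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. \textbf{98} (1976), 1059--1078.

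\bibitem[Va67]{Va67} S.~R.~S. Varadhan, \emph{On the behavior of the fundamental solution of the heat equation with variable coefficients}, Comm. Pure Appl. Math. \textbf{20} (1967), 431--455.

\bibitem[Wa00]{Wa00} K.~Watanabe, \emph{Plane domains which are spectrally determined}, Ann. Global Anal. Geom. \textbf{18} (2000), 447--475.

\bibitem[Wo79]{Wo79} S.~Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. (2) \textbf{109} (1979), 323--351.

\bibitem[Ze09]{Ze09} S.~Zelditch, \emph{Inverse spectral problem for analytic domains, II: $\mathbb Z_2$-symmetric domains}, Ann. of Math. (2) \textbf{170} (2009), 205--269.

\bibitem[Zh26]{Zh26} J.~Zhou, \emph{Boundary analyticity and the Dirichlet spectrum of strictly convex plane domains}, arXiv:2612.42616.

\end{thebibliography}

\end{document}
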